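\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\prot}[1]{\textnormal{\textsc{#1}}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Lot}{\mathsf{Lot}}
\newcommand{\Rank}{\mathsf{Rank}}
\newcommand{\Flag}{\mathsf{Flag}}
\newcommand{\Gone}{\mathsf{Gone}}
\newcommand{\Ptr}{\mathsf{Ptr}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}

\title{Test-and-Set Against an Oblivious Scheduler\\ in Inverse-Ackermann Time}
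\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the test-and-set problem, asynchronous players contend for one resource and must choose exactly one winner, using only private coins and reads and writes of shared memory. This is the basic form that contention resolution takes in shared memory. Against an oblivious scheduler, the best known protocol dates from 2012: with $k$ contending players, the slowest player takes $O(\log^* k)$ steps in expectation.

We show that $\log^* k$ is not the true complexity of the problem. Our main result is a protocol in which the slowest player takes $O(\alpha(k))$ steps in expectation, where $\alpha$ is the inverse Ackermann function. The protocol uses ordinary registers, is correct under every schedule, and needs no clock, no shared randomness, and no knowledge of $k$. With unit-cost snapshots, we obtain the optimal bound of $O(1)$.

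The main idea is to keep the losers working. An oblivious scheduler cannot tell a rare survivor from the many players that lost alongside it, so it has to schedule them alike. We show that these players can act as a parallel computer on the survivor's behalf.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In a \defn{contention-resolution problem}, several \defn{players} want the same resource and must arrange for one of them to have it alone. Bender et al.~\cite{BenderEtAl26} recently asked what happens when an adversarial \defn{scheduler} controls when each player acts. For players that communicate through a broadcast channel, they found that the answer depends on shared state. With a global clock and shared randomness, $n$ players can all succeed using $O(n\log n)$ channel steps in expectation. With neither, even an \defn{oblivious} scheduler, which fixes the schedule in advance, can force $\Omega(n^2/\log n)$ steps.

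One motivation for their model is that players may be processes, which an operating system can delay at any time. Such processes usually have shared state of another kind, since they can read and write shared memory. In that setting, the task of singling out one player is called \defn{test-and-set}. Each player must return ``win'' or ``lose'' without waiting for the others, and exactly one may win. Test-and-set is a standard building block for locks and renaming, and it cannot be solved deterministically from reads and writes, even for two players~\cite{Herlihy91}. The \defn{cost} of a randomized protocol is the expected number of steps taken by the slowest player.

Work on this cost goes back more than thirty years. We write $n$ for the number of players in the system and $k$ for the number that contend. The known bounds depend on two features of the model.
\begin{enumerate}
\item \textbf{What the scheduler sees.} Against a scheduler that sees all past coin flips, the cost is $O(1)$ for two players~\cite{TrompV02}, and tournaments give $O(\log n)$~\cite{AfekGTV92} and $O(\log k)$~\cite{AlistarhAGGG10} in general. Against an oblivious scheduler, Alistarh and Aspnes~\cite{AlistarhA11} achieved $O(\log\log n)$. In 2012, Giakkoupis and Woelfel~\cite{GiakkoupisW19} improved this to $O(\log^* k)$.
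\item \textbf{What a step can do.} If a player can read an entire array in one step (a \defn{unit-cost snapshot}), then even consensus costs only $O(\log^* n)$ against an oblivious scheduler~\cite{Aspnes15}. In message passing, where a player can contact everyone in one round, leader election takes $O(\log^* k)$ rounds against the stronger scheduler~\cite{AlistarhGV15}.
\end{enumerate}
Later work has addressed the number of registers~\cite{GiakkoupisHHW15}, lower bounds under bounded write contention~\cite{AlistarhGN21}, and the number of steps taken by a player that runs alone~\cite{AlistarhE26}. To our knowledge, the cost of $O(\log^* k)$ has not been improved, with or without snapshots.

The function $\log^*$ arises in the same way in all of these protocols. Each repeats a constant-time filter that reduces the number of candidates from $k$ to roughly $\log k$. It is natural to ask whether this is the best that players can do against an oblivious scheduler. We show that it is not.

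\paragraph{Results.} Our first result settles the cost when snapshots are available.

\begin{restatable}{theorem}{thmsnapshot}
\label{thm:snapshot}
With unit-cost snapshots, there is a test-and-set protocol whose cost against any oblivious scheduler is $O(1)$.
\end{restatable}

In this protocol, every player announces itself and then enters a one-step lottery, in which only a constant number of the earliest players get lucky. The others withdraw, and then lose if they can see someone who has announced and not withdrawn. The scheduler may pause the lucky players, but their announcements remain visible.

With ordinary registers, the difficulty is to \emph{find} one of these few announcements among many withdrawn ones. Our main result is that this can be done at almost no cost.

\begin{restatable}{theorem}{thmmain}
\label{thm:main}
There is a test-and-set protocol from read/write registers whose cost against any oblivious scheduler is $O(\alpha(k))$, where $k$ is the number of contending players. The players need no clock, no shared randomness, and no knowledge of $k$.
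\end{restatable}

The function $\alpha$ grows more slowly than $\log^*$, than the iterated $\log^*$, and than every later function in that sequence. Theorem~\ref{thm:main} therefore rules out all of these as lower bounds. Its constants are large, and its interest lies in what it says about the complexity of the problem.

The protocol starts with the filter of~\cite{GiakkoupisW19}, in which a player draws rank $r$ with probability $2^{-r}$ and about one player of each rank survives. Earlier protocols discard the losers, whereas we keep them. The scheduler does not know which of roughly $2^r$ players drew rank $r$. However it treats the survivor, it is likely to treat a huge number of losers in the same way. Each of these losers guesses a small piece of work and does it, and together they let the survivor search a table of size $r^{\Omega(1)}$ in $O(1)$ steps. Since a survivor's searching power is limited by its own rank, we merge the ranks in a hierarchy of blocks, and this hierarchy has depth $O(\alpha(k))$.

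Several ingredients come from earlier work. The rank filter and the reduction from test-and-set to filters are due to Giakkoupis and Woelfel~\cite{GiakkoupisW19}. Choosing at random between a read and a write is the sifting idea of Alistarh and Aspnes~\cite{AlistarhA11}. Announcing before flipping a coin, and losing to anyone still undecided, is the poison-pill idea of Alistarh, Gelashvili, and Vladu~\cite{AlistarhGV15}. Block hierarchies of inverse-Ackermann depth are familiar from data structures~\cite{Tarjan75}. The new parts are the constant-cost combination of sifting with the poison pill, and the use of losers to carry out the search.

\section{Preliminaries}
\label{sec:prelims}

We use the standard asynchronous shared-memory model, as in~\cite{GiakkoupisW19}. All logarithms are in base $2$.

\paragraph{Players and registers.} Each player has a distinct ID and private random bits. The players share atomic \defn{registers}, which any player may read or write. Registers are initially $0$ unless we say otherwise. A \defn{step} is one read or one write, and local computation is free. We allow countably many registers, and explain at the end of Section~\ref{sec:analysis} how to use only $n^{1+o(1)}$. In Section~\ref{sec:snapshot} only, a step may also be a snapshot.

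\paragraph{The scheduler.} An oblivious scheduler fixes a sequence of IDs before the execution begins, and the players take steps in that order. A player that has already returned skips its turns. The scheduler knows the protocol but not the random bits. We write $k$ for the number of distinct players in the sequence.

\paragraph{Test-and-set and its cost.} In a test-and-set protocol, at most one player wins, and if all players that start also finish, then exactly one wins. Moreover, no player may lose before the winner starts, which makes the protocol linearizable. These properties must hold in every execution. The cost under a given scheduler is $\E[\max_p T_p]$, where $T_p$ is the number of steps that player $p$ takes.

\paragraph{Sifters.} A \defn{sifter} is a protocol in which each player either \defn{survives} or \defn{loses}. The only requirement is that, in every execution in which at least one player starts and all who start finish, at least one survives. We pad our sifters with dummy reads so that all players take the same number of steps. An oblivious schedule then fixes the time of every step. When bounding the number of survivors, we may assume that all players who start finish, since the missing steps can be appended to the end of the schedule.

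\paragraph{The inverse Ackermann function.} Let $\Ack_0(x)=x+1$, and let $\Ack_{j+1}(x)$ be the result of applying $\Ack_j$ to $x$ a total of $x$ times. For $x\ge1$, this quantity is nondecreasing in both $j$ and $x$. Define
\[
\alpha(k)=\min\{j\ge 1:\Ack_j(2)\ge k\}.
\]
For comparison, $\log^*$ is essentially the inverse of the single function $\Ack_3$.

\section{Basic Tools}
\label{sec:tools}

This section reduces test-and-set to the design of sifters, and records two counting lemmas that we will apply to schedules.

\paragraph{From sifters to test-and-set.} We use two known objects. A \defn{splitter}~\cite{Lamport87,MoirA95} is deterministic and tells each player to stop, go left, or go right. If $\ell\ge1$ players enter, then at most one stops, at most $\ell-1$ go left, and at most $\ell-1$ go right. A player takes at most four steps, and exactly four if it goes right. The \defn{two-player test-and-set} of Tromp and Vit\'anyi~\cite{TrompV02} takes $O(1)$ expected steps, even against a scheduler that sees all past coin flips. The following construction is that of~\cite[Section~3.2]{GiakkoupisW19}, with sifters of doubling lengths.

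\begin{lemma}[Accounting lemma]
\label{lem:accounting}
For each power of two $L\ge2$, let $\mathcal S_L$ be a sifter that takes $O(L)$ steps. Then there is a test-and-set protocol with the following property. Suppose that for all $L\ge L^*$ and all oblivious schedules of at most $k$ players, $\mathcal S_L$ has more than $L/2$ survivors with probability at most $1/10$. Then the cost with $k$ players is $O(L^*)$.
\end{lemma}

\begin{proof}
A player first reads a doorway register. It loses if the register is set, and otherwise sets it. It then performs iterations $j=1,2,\ldots$, each on fresh registers. If $j\ge2$ is a power of two, the iteration begins with $\mathcal S_j$, and a player that loses there loses overall. The player next enters the $j$-th splitter. If it goes left it loses, and if it goes right it starts iteration $j+1$. If it stops, it plays two-player test-and-set objects $\mathcal T_j,\mathcal T_{j-1},\ldots,\mathcal T_1$ in order. It loses as soon as it loses one of them, and it wins if it wins them all.

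\head{Correctness.} The object $\mathcal T_j$ is used only by the player that stopped at splitter $j$ and by the winner of $\mathcal T_{j+1}$. Hence at most one player wins $\mathcal T_1$. Let $J$ be the last iteration that anyone enters. Each splitter removes a player, so $J\le k$. If all players finish, then someone reaches splitter $J$, nobody goes right, and not everybody goes left. So someone stops, and each of $\mathcal T_J,\ldots,\mathcal T_1$ has a winner. Finally, a player that starts after another has finished loses at the doorway.

\head{Cost.} We may assume that $L^*\ge 2$ is a power of two. Fix a power of two $L\ge L^*$, and condition on the random bits used in iterations before $L$. This determines which players enter iteration $L$ and the times of their steps, so $\mathcal S_L$ runs under an oblivious schedule. If it has at most $L/2$ survivors, then the next $L/2$ splitters remove them all. Thus $\Prb[J\ge 2L]\le\Prb[J\ge L]/10$, which gives $\E[J]=O(L^*)$.

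Each player takes $O(J)$ steps in sifters and splitters. At most $J$ two-player objects are used, and $J$ is independent of their random bits. So the expected total number of steps in these objects is $O(\E[J])$.
\end{proof}

\paragraph{The counting lemmas.} The next two lemmas will show that most players have many others that are scheduled in a useful way relative to them. All parameters are positive integers.

\begin{lemma}[Nesting lemma]
\label{lem:nesting}
Suppose that each player $p$ in a finite set has a pair $(u_p,v_p)\in\{1,\ldots,D\}^2$. For all but at most $N(2D/\lambda+1)$ players $p$, there are $N$ players $q$ with $u_q>u_p-\lambda$ and $v_q<v_p+\lambda$.
\end{lemma}

\begin{proof}
Group the players by the value of $\lfloor u_p/\lambda\rfloor+\lfloor v_p/\lambda\rfloor$. There are at most $2D/\lambda+1$ groups. Sort each group in decreasing order of $\lfloor u_p/\lambda\rfloor$. If $q$ precedes $p$, then $\lfloor u_q/\lambda\rfloor\ge\lfloor u_p/\lambda\rfloor$ and $\lfloor v_q/\lambda\rfloor\le\lfloor v_p/\lambda\rfloor$, which gives both inequalities. So only the first $N$ players of each group can fail.
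\end{proof}

\begin{lemma}[Crowding lemma]
\label{lem:crowding}
Let $X\subseteq\{1,\ldots,D\}$. For all but at most $N(D/w+1)$ elements $x\in X$, the open interval $(x-w,x)$ contains at least $N$ elements of $X$.
\end{lemma}

\begin{proof}
Cut $\{1,\ldots,D\}$ into at most $D/w+1$ segments of length at most $w$. Only the first $N$ elements of $X$ in each segment can fail.
\end{proof}

\section{The Simplest Setting: Unit-Cost Snapshots}
\label{sec:snapshot}

We now describe the sifter on which both theorems are based. Its last step is a search, which we leave abstract so that we can implement it in two ways.

The players that run the sifter are called \defn{contenders}. Each contender has a \defn{cell} $c$, which indexes two registers $\In[c]$ and $\Out[c]$. Different contenders may have the same cell. A cell $d$ is \defn{pending} while $\In[d]=1$ and $\Out[d]=0$. It is a \defn{witness} for $c$ if it is pending at some moment at which $\Out[c]=1$.

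\begin{definition}[The \prot{Step-Aside} protocol]
Fix an integer $t\ge1$. A contender with cell $c$ does the following.
\begin{enumerate}[itemsep=1pt]
\item \textbf{Announce.} Write $\In[c]\gets1$.
\item \textbf{Enter the lottery.} Choose $y\in\{1,\ldots,2t\}$ uniformly and flip a fair coin. On heads, write $\Lot[y]\gets1$. On tails, read $\Lot[y]$. A contender that reads $0$ is \defn{lucky}. It survives and skips the remaining steps.
\item \textbf{Withdraw.} Write $\Out[c]\gets1$.
\item \textbf{Search.} Look for a witness for $c$. Lose if the search reports that there is one, and survive otherwise.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:safe}
If the search never reports a witness when there is none, then \prot{Step-Aside} is a sifter.
\end{lemma}

\begin{proof}
Suppose that all contenders finish. A lucky contender survives, so assume that there is none. Then every contender withdraws. Let $c$ be the last cell for which $\Out[c]$ changes from $0$ to $1$. From that moment on, no cell is ever pending. So $c$ has no witness, and a contender with cell $c$ survives.
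\end{proof}

Call a contender an \defn{anchor} if it is lucky and no other contender has its cell. Once an anchor has announced, its cell is pending forever. Call a contender \defn{covered} if it is not lucky and its lottery step comes after that of some anchor. A covered contender has a witness available during its whole search.

\begin{lemma}[Lottery lemma]
\label{lem:lottery}
Suppose that $m$ contenders run \prot{Step-Aside} under an oblivious schedule. Suppose that their cells are either distinct, or independent and uniform in a set of size at least $256m$. Then, with probability at least $1-3\cdot2^{-t/5}$, all but at most $9t$ contenders are covered.
\end{lemma}

\begin{proof}
The order of the lottery steps is fixed by the schedule. It suffices to show that at most $8t$ contenders are lucky and that, if $m>t$, one of the first $t$ is an anchor.

\head{Few contenders are lucky.} Consider the coin flips of the contenders that choose a lottery register that is still $0$. Each head sets such a register, so there are at most $2t$ heads. If more than $8t$ contenders are lucky, then the first $8t$ of these fair flips contain at most $2t$ heads. By Hoeffding's inequality, this has probability at most $e^{-t}$.

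\head{An anchor comes early.} If the cells are random, reveal them one at a time, leaving the first $t$ contenders for last. Each of these $t$ picks an occupied cell with conditional probability at most $1/256$. So at least $t/4$ of them do so with probability at most $2^t\cdot256^{-t/4}=2^{-t}$. Each such pick spoils the cells of at most two of the $t$ contenders. Thus, except with probability $2^{-t}$, at least $t/2$ of them have cells of their own.

When one of these contenders enters the lottery, fewer than $t$ of the $2t$ registers are set. It is therefore lucky with conditional probability at least $1/4$. The probability that none of them is lucky is at most $(3/4)^{t/2}\le2^{-t/5}$.
\end{proof}

\thmsnapshot*

\begin{proof}
Run \prot{Step-Aside} with $t=25$, using IDs as cells, and implement the search with one snapshot of $\In$ and $\Out$. Every covered contender loses. By Lemma~\ref{lem:lottery}, more than $225$ players survive with probability at most $3/32$. Now apply Lemma~\ref{lem:accounting}, with this sifter as every $\mathcal S_L$ and with $L^*=512$.
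\end{proof}

\section{Extending to Ordinary Registers}
\label{sec:registers}

\paragraph{Why the search is hard.} Without snapshots, a contender can inspect only a few cells. The anchors cannot be relied on to advertise themselves, since the scheduler can pause the earliest contenders just after their lottery steps. A register that points to a pending cell is also unreliable. That cell may withdraw, and the scheduler can keep delayed writers in reserve to overwrite good pointers with stale ones.

We now build a sifter \prot{Crowd-Search}$_L$, for each power of two $L\ge2$, in which other players do the searching. It consists of a short opening and $L$ \defn{phases} of constant length.

\subsection{The \texorpdfstring{\prot{Crowd-Search}}{Crowd-Search} Protocol}

\paragraph{The opening.} Each player draws a \defn{rank} $\rho\ge1$ and, independently, a \defn{post} $h\ge1$, where
\[
\Prb[\rho=r]=2^{-r}\qquad\text{and}\qquad\Prb[h=r]=\frac1{r(r+1)}.
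\]
The post is the rank that the player offers to help. The player then takes three steps.
\begin{enumerate}[itemsep=1pt]
\item Write $\Rank[\rho]\gets1$.
\item Read $\Rank[h+1]$. If it is $0$, the player is a \defn{helper}.
\item Read $\Rank[\rho+1]$. If it is $0$, the player is a contender.
\end{enumerate}
A player may have both roles or neither.

\paragraph{Blocks.} Let
\[
b(r)=\lfloor r^{1/5}\rfloor,\qquad b_0=10\log L,\qquad a_0=b_0^5.
\]
We partition the ranks $a_0,a_0+1,\ldots$ into intervals called \defn{blocks}, at levels $0,1,\ldots,L+1$. A level-$0$ block is a single rank. The level-$i$ blocks are formed from left to right: the one that starts at rank $a$ is the union of $b(a)$ consecutive level-$(i-1)$ blocks, and is called their \defn{parent}.

Consider a block of level at most $L$ that starts at rank $a$, and whose parent starts at rank $a'$. Its \defn{table size} and \defn{lottery size} are
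\[
M=2304\,b(a)^2\qquad\text{and}\qquad t=b(a').
\]
In phase $i$, the contenders whose ranks lie in the same level-$i$ block run \prot{Step-Aside} together. They use that block's value of $t$, and fresh uniformly random cells in $\{1,\ldots,M\}$. Each block has its own registers in each phase. The aim is to leave at most $9t$ contenders in each block. If the previous phase achieved this, then at most $9b(a)^2=M/256$ contenders enter, as Lemma~\ref{lem:lottery} requires.

\paragraph{Helping.} A block has three more arrays, with the following meanings.
\begin{itemize}[itemsep=1pt]
\item $\Flag[c]=1$ means that cell $c$ has a witness.
\item $\Gone[c,S]=1$, for a set of cells $S$ not containing $c$, means that $\Out[d]=1$ for all $d\in S$. Initially $\Gone[c,\emptyset]=1$.
\item $\Ptr[r,c]$, if nonzero, is a cell that a contender with rank $r$ and cell $c$ should inspect.
\end{itemize}
A \defn{job} is a triple $(c,d,S)$, where $c\ne d$ are cells and $S$ is a set of cells not containing $c$. For a rank $r$ in the block and $0\le s<M$, let
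\[
H_r=2^{3000\,b(r)^2}\qquad\text{and}\qquad\pi_s=H_r^{-9(M-s+1)}.
\]

To run \prot{Help} in phase $i$, a helper with post $r\ge a_0$ uses the level-$i$ block containing $r$. It draws a uniformly random job $(c,d,S)$ and flips a coin that is heads with probability $\pi_{|S|}$. It then reads
\[
\Out[c],\quad\Gone[c,S],\quad\In[d],\quad\Out[d]
\]
in this order. If the last two reads return $1$ and $0$, then it \defn{saw $d$ pending}. Finally, it performs three conditional writes.
\begin{enumerate}[itemsep=1pt]
\item If it read $\Out[c]=1$ and saw $d$ pending, it writes $\Flag[c]\gets1$.
\item If it read $\Gone[c,S]=1$ and $\Out[d]=1$, it writes $\Gone[c,S\cup\{d\}]\gets1$.
\item If it read $\Gone[c,S]=1$, saw $d$ pending, and flipped heads, it writes $\Ptr[r,c]\gets d$.
\end{enumerate}

To run \prot{Probe}, a contender with rank $r$ and cell $c$ reads $\Ptr[r,c]$. If this holds a cell $d$, the contender reads $\Out[d]$. The probe \defn{succeeds} if that read returns $0$.

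\begin{definition}[The \prot{Crowd-Search}$_L$ protocol]
After the opening, every player performs phases $1,\ldots,L$. Each phase has $29$ steps:
\begin{center}
\begin{tabular}{ll}
steps 1--3: & announce, enter the lottery, withdraw;\\
steps 4--12: & \prot{Help}, then \prot{Probe};\\
steps 13--19: & \prot{Help};\\
steps 20--28: & \prot{Help}, then \prot{Probe};\\
step 29: & read $\Flag[c]$ for the player's own cell $c$.
\end{tabular}
\end{center}
The \prot{Help} steps are performed by all helpers with post at least $a_0$. The other steps are performed by the current contenders with rank at least $a_0$, except that a lucky contender skips those after step~2. Every skipped step or write is replaced by a dummy read.

A contender that has a successful probe, or reads $\Flag[c]=1$, stops being a contender at the end of the phase. After phase $L$, the remaining contenders survive, including those of rank less than $a_0$. All other players lose.
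\end{definition}

The flags and the pointers handle two different kinds of schedule. If a contender runs slowly compared with the other players, then some helper sees it withdraw, finds a witness, and sets its flag in time. If it runs quickly, then no cell is likely to withdraw while it runs, and it only needs an up-to-date pointer. The probabilities $\pi_s$ provide one. A stale helper has certified a smaller set $S$ than an up-to-date helper, so it is far less likely to write.

\subsection{Correctness and Cost}

\begin{lemma}
\label{lem:crowd-safe}
\prot{Crowd-Search}$_L$ is a sifter that takes $29L+3$ steps.
\end{lemma}

\begin{proof}
The registers $\In$ and $\Out$ only change from $0$ to $1$. So if a helper sets $\Flag[c]$, then $d$ was pending and $\Out[c]=1$ at the moment it read $\Out[d]$. Also, $\Ptr[r,c]$ only ever holds cells $d$ with $\In[d]=1$, and a contender probes only after withdrawing. So a successful probe has found a witness.

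Now suppose that all players finish. A player of maximum rank becomes a contender in the opening. If its rank is less than $a_0$, it survives. Otherwise, by Lemma~\ref{lem:safe}, every phase leaves at least one contender.
\end{proof}

The next lemma shows that $\alpha(k)+O(1)$ levels suffice to merge all ranks that are likely to occur.

\begin{lemma}
\label{lem:growth}
If $L\ge\alpha(k)+10$, then the second level-$L$ block starts at a rank of at least $k$.
\end{lemma}

\begin{proof}
Let $g_0(a)=a+1$, and let $g_i(a)$ be the result of applying $g_{i-1}$ to $a$ a total of $b(a)$ times. If a level-$i$ block starts at $a$, then the next one starts at $g_i(a)$.

Let $a\ge a_0$. Since $b$ is nondecreasing, induction on $i$ gives $g_i(a)\ge a+b(a)^i$. In particular, $g_{10}(a)\ge b(a)^{10}\ge(b(a)+1)^5$. This is the case $j=0$ of the inequality
\[
b\big(g_{10+j}(a)\big)\ge\Ack_j\big(b(a)\big)\qquad\text{for all }a\ge a_0.
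\]
Applying the inequality for $j$ a total of $b(a)$ times gives it for $j+1$. Hence $g_L(a_0)\ge\Ack_{L-10}(2)\ge k$.
\end{proof}

It remains to bound the number of survivors, which we do in Section~\ref{sec:analysis}.

\begin{restatable}{proposition}{propsift}
\label{prop:sift}
Suppose that $L\ge\alpha(k)+10$. Under any oblivious schedule of at most $k$ players, \prot{Crowd-Search}$_L$ has more than $L/2$ survivors with probability $O((\log L)^6/L)$.
\end{restatable}

\thmmain*

\begin{proof}
Apply Lemma~\ref{lem:accounting} with $\mathcal S_L=\prot{Crowd-Search}_L$. By Lemma~\ref{lem:crowd-safe} and Proposition~\ref{prop:sift}, its hypothesis holds with $L^*=\alpha(k)+O(1)$.
\end{proof}

\section{Why the Helpers Suffice}
\label{sec:analysis}

Fix an oblivious schedule in which all players finish. We may assume that $L$ exceeds any absolute constant that we need. We treat each player's rank as independent of a string of \defn{other bits}, which determines its post, cells, jobs, and coin flips.

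We first show that almost all players who might become contenders of a given rank would receive the help they need. We then show that, with high probability, the actual contenders are among these players and do not get in each other's way.

\paragraph{Notation for one rank and one phase.} Fix a rank $r\ge a_0$ and a phase $i$. Write $b=b(r)$ and $H=H_r$. Let $M\le2304b^2$ be the table size of the level-$i$ block containing $r$, and set
\[
\lambda=H^5,\qquad w_s=H^6/\pi_s=H^{9(M-s)+15}\quad(0\le s<M),\qquad W=H^4w_0.
\]
We have $\log W=O(b^4)$ and $b^5\le r<(b+1)^5$. Since $b\ge10\log L$ is large, it follows that
\begin{equation}
\label{eq:sizes}
r(r+1)M^22^M\le H,\qquad 10Lb^2\,2^b\le H,\qquad WH^5\le2^r.
\end{equation}
By the first inequality, a given player has post $r$ and draws a given job in a given call to \prot{Help} with probability at least $1/H$.

The \defn{pool} of rank $r$ consists of the first $H2^r$ players to take a step, or of all players if there are fewer. It depends only on the schedule. A pool member is \defn{early} if it finishes its opening before any write to $\Rank[r+1]$. An early player with post $r$ is a helper, and a pool member with rank $r$ becomes a contender exactly when it is early.

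We measure time by counting the steps that pool members take in phase $i$. The \defn{position} of any step of the execution is the number of such steps up to and including it. Positions are at most $D=29H2^r$, and the phase-$i$ steps of pool members have distinct positions.

Each early player has two \defn{flanks} in phase $i$, namely its steps 3--12 and its steps 20--29. Each flank contains one \prot{Help} and one \prot{Probe}. A flank is a \defn{sprint} if its first and last positions differ by less than $\lambda$.

\subsection{Most Players Would Be Helped}

Call an early player $p$ \defn{typical} if the following hold.
\begin{enumerate}[label=(T\arabic*),itemsep=1pt]
\item If $p$ has no sprint, then at least $H^2$ early players take their steps 13--19 between steps 3 and 29 of $p$.
\item If $p$ has a sprint starting at position $x$, then for every $w\in\{w_0,\ldots,w_{M-1},W\}$, at least $w/H^3$ sprints lie entirely within the positions $(x-w,x)$.
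\end{enumerate}

\begin{lemma}
\label{lem:typical}
Whatever the ranks are, at most $2^r/H$ early players are not typical.
\end{lemma}

\begin{proof}
For (T1), apply Lemma~\ref{lem:nesting} to the early players with $N=H^2$, where $u_p$ and $v_p$ are the positions of steps 13 and 19 of $p$. If $p$ has no sprint, then its step 3 has position at most $u_p-\lambda$, and its step 29 has position at least $v_p+\lambda$. So (T1) fails for at most $58\cdot2^r/H^2+H^2$ players.

For (T2) and a given $w$, apply Lemma~\ref{lem:crowding} to the starting positions of the sprints, with $N=2w/H^3\ge w/H^3+\lambda$. Of the sprints that start in $(x-w,x)$, all but at most $\lambda$ also end before $x$. So (T2) fails at this $w$ for at most $58\cdot2^r/H^2+2w/H^3$ players.

By~\eqref{eq:sizes}, the total is at most $(M+2)\cdot59\cdot2^r/H^2\le2^r/H$.
\end{proof}

Being typical depends only on the schedule and on which players are early. We next consider the helpers' random choices. A typical player $p$ with no sprint is \defn{well served} if every job is performed by a helper with post $r$ between steps 3 and 29 of $p$. A typical player whose first sprint starts at $x$ is \defn{well served} if the following hold.
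\begin{enumerate}[label=(S\arabic*),itemsep=1pt]
\item The positions $(x-W,\,x-w_0]$ contain $M$ disjoint intervals, in each of which every job is performed by a helper with post $r$.
\item Every job $(c,d,S)$ is performed with heads, by a helper with post $r$, within the positions $(x-w_{|S|},\,x)$.
\item For $1\le s<M$, no pool member with post $r$ draws a job with $|S|<s$ and flips heads in a \prot{Help} that ends at a position in $(x-w_s,\,x+\lambda)$.
\end{enumerate}

\begin{lemma}
\label{lem:served}
Conditioned on all ranks, a given typical player fails to be well served with probability at most $1/H^2$.
\end{lemma}

\begin{proof}
Fix one call to \prot{Help} for each of $H^2$ distinct early players. There are at most $H$ jobs. So, except with probability $H(1-1/H)^{H^2}\le He^{-H}$, every job is performed in one of these calls by a helper with post $r$. By (T1), this handles a player with no sprint. Now suppose that the first sprint starts at $x$.

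For (S1), property (T2) gives at least $W/H^3=Hw_0$ sprints within $(x-W,x)$. Fewer than $w_0$ of them end after $x-w_0$, so at least $w_0\ge H^{15}$ remain. From these, greedily choose sprints that are disjoint in time and belong to distinct players. Each choice uses up at most $2\lambda$ sprints, so we obtain at least $MH^2$. Split the first $MH^2$ into $M$ consecutive groups of size $H^2$. Then (S1) fails with probability at most $MHe^{-H}$.

For (S2), fix a job with $|S|=s$. By (T2), at least $w_s/(2H^3)$ distinct early players have a sprint within $(x-w_s,x)$. Each of them independently has post $r$, draws this job in that sprint, and flips heads with probability at least $\pi_s/H$. Since $w_s\pi_s=H^6$, the probability that none does is at most $e^{-H^2/2}$. So (S2) fails with probability at most $He^{-H}$.

For (S3), fix $s$. At most $2w_s$ calls to \prot{Help} end in the given range, and each causes a violation with probability at most $\pi_{s-1}=\pi_s/H^9$. So (S3) fails with probability at most $2M/H^3$ in total.

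The three bounds sum to less than $1/H^2$.
\end{proof}

\subsection{Contenders Rarely Interfere}

A pointer can still go bad if another contender announces or withdraws at about the time it is used. Say that a player $u$ \defn{disturbs} a pool member $p\ne u$ if, in phase $i$, step 1 or step 3 of $u$ has a position within $W$ of the position of some step of $p$. This relation depends only on the schedule, and each player disturbs at most $2(2W+1)\le5W$ pool members.

The contenders that $p$ meets may depend on the rank of $p$. To avoid this dependence, we define two sets of players that will contain them all.
\begin{itemize}[itemsep=1pt]
\item A \defn{low rival} of rank $r$ is a player that has some rank $r'\in[a_0,r]$ and belongs to the pool of rank $r'$.
\item For $1\le j\le L$, consider the ranks above $r$ that share a level-$j$ block with $r$ but not a level-$(j-1)$ block. Let $U_j(r)$ be the set of players with these ranks that enter phase $j$ as contenders. A \defn{high rival} of rank $r$ is a member of some $U_j(r)$ with $|U_j(r)|\le9b^2$.
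\end{itemize}

Call the rank $r$ \defn{good} if the following hold.
\begin{enumerate}[label=(G\arabic*),itemsep=1pt]
\item Every contender with rank $r$ and every helper with post $r$ belongs to the pool.
\item In every phase, every early player with rank $r$ is typical, is well served, and is not disturbed by any rival of rank $r$.
\end{enumerate}

\begin{lemma}
\label{lem:good}
Each rank $r\ge a_0$ is good with probability at least $1-2^{-b(r)}$.
\end{lemma}

\begin{proof}
If the pool contains all players, then (G1) is trivial. Otherwise, some pool member has rank $r+1$ except with probability $(1-2^{-r-1})^{H2^r}\le e^{-H/2}$. That player sets $\Rank[r+1]$ before anyone outside the pool starts, which gives (G1). For (G2), fix a phase.

\head{Typicality and high rivals.} Condition on which players have rank greater than $r$, on the ranks of those players, and on everyone's other bits. This determines the early players, and hence the typical ones.

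It also determines each $U_j(r)$. Indeed, the set of contenders that a level-$(j-1)$ block passes on to phase $j$ depends only on the contenders with ranks in that block and the helpers with posts in that block. For the blocks that make up $U_j(r)$, all these ranks and posts exceed $r$. So the opening reads that assign these roles are reads of registers written only by players of rank greater than $r$.

There are at most $9Lb^2$ high rivals. Under the conditioning, any given player has rank $r$ with probability at most $2^{-r}/(1-2^{-r})\le2^{1-r}$. By Lemma~\ref{lem:typical} and~\eqref{eq:sizes}, the probability that some early player with rank $r$ is atypical, or is disturbed by a high rival, is at most
\[
2^{1-r}\big(2^r/H+9Lb^2\cdot5W\big)\le3/H.
\]

\head{Low rivals.} Now drop the conditioning. The expected number of low rivals is at most $\sum_{r'=a_0}^rH_{r'}\le rH\le H^2$. Whether $u$ is a low rival depends only on the rank of $u$, which is independent of the rank of any $p\ne u$. So some low rival disturbs a pool member with rank $r$ with probability at most $H^2\cdot5W\cdot2^{-r}\le1/H$.

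\head{Service.} The expected number of pool members with rank $r$ is at most $H$. By Lemma~\ref{lem:served}, one of them is typical but not well served with probability at most $1/H$.

\medskip
Summing over the phases, the rank fails to be good with probability at most $e^{-H/2}+5L/H$, which is at most $2^{-b}$ by~\eqref{eq:sizes}.
\end{proof}

The next lemma shows that, for a good rank, the helpers are as useful as a snapshot.

\begin{lemma}[Search lemma]
\label{lem:search}
Let $p$ be a contender that is covered in phase $i$ and whose rank $r$ is good. Suppose that every other contender of its block in that phase is a rival of rank $r$. Then $p$ stops being a contender at the end of the phase.
\end{lemma}

\begin{proof}
By (G1), $p$ is early, and so by (G2) it is well served. Let $c$ be its cell. Let $g\ne c$ be the cell of an anchor whose lottery step precedes that of $p$.

\head{If $p$ has no sprint.} Some helper performs the job $(c,g,\emptyset)$ between steps 3 and 29 of $p$. It reads $\Out[c]=1$ and sees $g$ pending. So it sets $\Flag[c]$ before $p$ reads it.

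\head{If $p$ has a sprint.} Let $x$ be the start of its first sprint. Let $I$ be the stretch of the execution from the first step with position greater than $x-W$ to the end of that sprint. No other contender of the block disturbs $p$, so none of them announces or withdraws during $I$. Hence the anchor announced before $I$, and $g$ is pending throughout $I$. Moreover, the set
\[
S^*=\{d\ne c:\Out[d]=1\}
\]
does not change during $I$. Write $S^*=\{d_1,\ldots,d_s\}$, where $s<M$.

In the $j$-th interval given by (S1), a helper performs the job $(c,d_j,\{d_1,\ldots,d_{j-1}\})$. By induction on $j$, it sets $\Gone[c,\{d_1,\ldots,d_j\}]$. So $\Gone[c,S^*]=1$ by position $x-w_0$. By (S2), a helper with post $r$ then performs the job $(c,g,S^*)$ with heads within $(x-w_s,x)$, and writes $\Ptr[r,c]$.

It follows that the probe in the sprint of $p$ reads a cell $d$ that was written at a position in $(x-w_s,x+\lambda)$. Let $(c,d,S)$ be the job of its writer. That writer has post $r$ and flipped heads, and by (G1) it belongs to the pool. So (S3) gives $|S|\ge s$.

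On the other hand, $\Gone[c,S]$ is only ever set after $\Out[d']=1$ for all $d'\in S$, by induction on the writes to $\Gone$. Since the writer read $\Gone[c,S]=1$, we have $S\subseteq S^*$, and therefore $S=S^*$. The writer read $\Out[d]=0$ after reading $\Gone[c,S^*]=1$, so $d\notin S^*$. Since also $d\ne c$, we have $\Out[d]=0$ throughout $I$, and the probe succeeds.
\end{proof}

\subsection{Counting the Survivors}

\propsift*

\begin{proof}
Call a level-$0$ block \defn{bad} if more than $9t$ players with that rank become contenders, where $t$ is the block's lottery size. For $1\le i\le L$, call a level-$i$ block \defn{bad} if at most $M/256$ contenders enter it in phase $i$, but more than $9t$ of them are not covered.

\head{Bad events are rare.} Consider a rank $r$, and list the players of rank $r$ or $r+1$ in order of their first steps. Each independently has rank $r$ with probability $2/3$, and every contender of rank $r$ precedes all players of rank $r+1$. Hence
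\begin{equation}
\label{eq:opening}
\Prb[\text{at least $y$ players of rank $r$ become contenders}]\le(2/3)^y.
\end{equation}
So a level-$0$ block is bad with probability at most $2^{-t}$.

For a block at level $i\ge1$, condition on all random choices of the opening and of the earlier phases. This fixes the entering contenders and the times of their steps. By Lemma~\ref{lem:lottery}, the block is bad with probability at most $3\cdot2^{-t/5}$.

At each level, at most one parent starts at a given rank $a$. It has $b(a)$ children, each with $t=b(a)$. Also, at most $(b+1)^5$ ranks $a$ have $b(a)=b$. Together with Lemma~\ref{lem:good}, this shows that some block is bad or some rank $r\ge a_0$ is not good with probability at most
\[
\sum_{b\ge10\log L}(b+1)^5\Big((L+1)\cdot b\cdot3\cdot2^{-b/5}+2^{-b}\Big)=O\!\left(\frac{(\log L)^6}{L}\right).
\]

\head{Every phase works.} Suppose that no block is bad and that every rank $r\ge a_0$ is good. We show by induction on $i\le L$ that each level-$i$ block has at most $9t$ contenders left after phase $i$, where phase $0$ is the opening. The case $i=0$ holds because no level-$0$ block is bad.

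Consider a level-$i$ block that starts at rank $a$. By induction, at most $b(a)\cdot9b(a)=M/256$ contenders enter it. So all but at most $9t$ of them are covered. Let $p$ be a covered contender with rank $r$. By Lemma~\ref{lem:search}, it suffices to show that every other contender $u$ of the block is a rival of rank $r$.

If the rank of $u$ is at most $r$, then $u$ is a low rival, by (G1) for its own rank. Otherwise, let $j\le i$ be the first level at which the two ranks share a block. Then $u\in U_j(r)$. That level-$j$ block starts at some rank $a'\le r$, so the induction hypothesis gives $|U_j(r)|\le9b(a')^2\le9b(r)^2$. Hence $u$ is a high rival, and the induction is complete.

\head{Adding up the survivors.} In particular, the first level-$L$ block has at most $9b_0\le L/4$ survivors.

By Lemma~\ref{lem:growth}, the second level-$L$ block starts at a rank $z\ge\max(k,a_0)$. The probability that any player has rank at least $z$ is at most $k2^{1-z}\le z2^{1-z}=O(1/L)$.

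Finally, by~\eqref{eq:opening}, the expected number of contenders with rank less than $a_0$ is at most $2a_0$. By Markov's inequality, there are more than $L/4$ of them with probability at most $8a_0/L=O((\log L)^5/L)$. So, except with probability $O((\log L)^6/L)$, at most $L/2$ players survive.
\end{proof}

\paragraph{Bounded memory.} Suppose that an upper bound $n$ on the number of players is known, and let $r_{\max}=\lceil\log n\rceil+7$. Let a player whose rank exceeds $r_{\max}$ survive outright, and let a player whose post exceeds $r_{\max}$ skip helping. Some rank exceeds $r_{\max}$ with probability at most $1/128$. The analysis of a contender relies only on helpers whose post equals its rank, so the hypothesis of Lemma~\ref{lem:accounting} still holds. Each phase now uses $2^{O(r_{\max}^{2/5})}=n^{o(1)}$ registers. The construction in Lemma~\ref{lem:accounting} has at most $n$ iterations, and thus at most $2n$ phases. So $n^{1+o(1)}$ registers suffice.

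\medskip
We have not proved a matching lower bound for ordinary registers. Our protocol needs many phases because a contender of low rank has few helpers, and so cannot search a table that is large enough for all the contenders above it. Whether this obstacle is inherent, or whether test-and-set has constant cost without snapshots, remains open.

\end{document}
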